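\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathfrak H}\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sp}{\operatorname{Sp}_4}
\newcommand{\dlog}{\operatorname{dlog}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title{The Mahler measure of a K3 hypersurface of Picard number 19}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We prove that the Mahler measure of
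$(x+1/x)(y+1/y)(z+1/z)-4\sqrt2$ equals
$512\,\pi^{-5}L(\Sym^2E_0\otimes\chi_{-4},3)$, where $E_0$ is an elliptic
curve of conductor $128$ without complex multiplication. The polynomial
defines a K3 surface of Picard number $19$. The same method gives, for every
non-CM elliptic curve $E/\Q$, an element of $K_3$ of $E\times E$ whose
regulator is the value $L(\Sym^2E\otimes\chi_{-4},3)$ predicted by Beilinson.

\section{Introduction}

The logarithmic Mahler measure of a nonzero Laurent polynomial $P$ in $n$
variables is
$$m(P)=\int_{[0,1]^n}\log|P(e(t_1),\dots,e(t_n))|\,dt_1\cdots dt_n,
\qquad e(t)=e^{2\pi it}.$$
In one variable it is given by Jensen's formula. In several variables
Deninger \cite{De} showed that it is often a regulator, so that Beilinson's
conjectures \cite{Bei} relate it to an $L$-function of the hypersurface $P=0$.
For elliptic curves this relation was explored by Boyd \cite{Bo} and Rodriguez
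Villegas \cite{RV}.

Bertin \cite{Ber} took up the case of K3 surfaces. For two pencils of generic
Picard number $19$ she wrote the measure as an Eisenstein--Kronecker series.
At certain members of Picard number $20$, where the lattice has complex
multiplication, she recognized this series as a Hecke $L$-value. Rogers
\cite{Ro} and Samart \cite{Sa1} treated further pencils, among them
$$R_k=\Bigl(x+\frac1x\Bigr)\Bigl(y+\frac1y\Bigr)\Bigl(z+\frac1z\Bigr)-k,$$
and many evaluations have followed; see for example \cite{BN,Fe,Zh}.

To our knowledge, none of them concerns a K3 surface of Picard number $19$,
which is the general case in these pencils. The relevant $L$-function is then
a symmetric square of degree three, and the lattice sum has no Euler product.
For $R_k$ this gap is pointed out by Samart \cite[\S3]{Sa2}. Our purpose is to
obtain such an evaluation.

Let $\chi=\chi_{-4}$. For an elliptic curve $E/\Q$ with Frobenius eigenvalues
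$\alpha_p,\beta_p$, put
$$L(\Sym^2E\otimes\chi,s)=\prod_p\bigl[(1-\chi(p)\alpha_p^2p^{-s})
(1-\chi(p)p^{1-s})(1-\chi(p)\beta_p^2p^{-s})\bigr]^{-1},$$
the product being over the odd primes of good reduction. The K3 surface
$R_k=0$ has a Shioda--Inose structure attached to
$y^2=(x-1)(x^2-\frac{k^2}{k^2-64})$ (see \cite{AOP}, \cite[\S3]{Sa2}). For
$k^2=32$ this is the curve
$$E_0:\ y^2=(x-1)(x^2+1)$$
of conductor $128$. Its $j$-invariant is $128$, so it has no complex
multiplication and the surface has Picard number $19$.

\begin{theo}\label{A}
We have
$$m\Bigl(\Bigl(x+\frac1x\Bigr)\Bigl(y+\frac1y\Bigr)\Bigl(z+\frac1z\Bigr)
-4\sqrt2\Bigr)=\frac{512}{\pi^5}\,L(\Sym^2E_0\otimes\chi,3).$$
\end{theo}

For a surface $A$, Beilinson's regulator maps
$H^3_{\mathcal M}(A,\Q(3))=K_3(A)^{(3)}_\Q$ to $H^2(A(\C),\R(2))$, which we
regard as $H^2(A(\C),\R)\subset H^2(A(\C),\C)$.

\begin{theo}\label{B}
Let $E$ be any elliptic curve over $\Q$ without complex multiplication. Let
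$\mathfrak c\in\Sym^2H^1(E(\C),\Q)$ be the component in $H^1\otimes H^1$ of the
class of the graph of complex conjugation. There is an element $\Xi$ in the
symmetric square summand of $H^3_{\mathcal M}((E\times E)_{\Q(i)},\Q(3))$, on
which $\operatorname{Gal}(\Q(i)/\Q)$ acts by $\chi$, such that
$$\operatorname{reg}(\Xi)=\pi^{-3}L(\Sym^2E\otimes\chi,3)\,\mathfrak c .$$
\end{theo}

For the motive $\Sym^2h^1(E)\otimes\chi$ the target of the regulator is the
line $\R\mathfrak c$. Theorem \ref{B} is therefore the weak form of
Beilinson's conjecture for this motive at $s=3$. We make no claim about the
integrality of $\Xi$ or the rank of the $K$-group. Nor do we evaluate the
measure at the other members of Picard number $19$ of the pencils above.

The idea is to uniformize the ambient torus, and not only the surface. The
torus is birational to a Siegel modular threefold, in such a way that its
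invariant $3$-form is a Siegel Eisenstein series of weight $3$ and
$R_{4\sqrt2}=0$ is a Humbert surface. Restricting a Siegel Eisenstein series to
such a surface produces the symmetric square. This last principle is the
pullback formula of Garrett \cite{Ga} and B\"ocherer, and we use an
off-diagonal shift as in \cite{BS}. Sangiovanni Vincentelli and Skinner have
applied it to $p$-adic Eisenstein classes in order to construct an Euler system
for the adjoint of a modular form (see the account in \cite{HKM}). What we add
is that one such class is an explicit Milnor symbol, and that this symbol
computes a Mahler measure.

The last section contains a numerical check, and a formula for the $L$-value as
an Eisenstein--Kronecker series.

\section{Some background on Siegel modular forms}

Write $Z=\sm{z_1}{z_2}{z_2}{z_3}$, $z_j=x_j+iy_j$, for a point of the Siegel
half-space $\HH_2$. The entries of other symmetric matrices are numbered in the
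same way. Put $Y=\Im Z$, $dZ=dz_1\wedge dz_2\wedge dz_3$ and $Z[n]={}^tnZn$.

\subsection*{Theta constants}
Let $\epsilon_0,\dots,\epsilon_3$ be $(0,0),(1,0),(0,1),(1,1)$. With sums over
$n\in\Z^2$, put
$$g_j=\sum_{n\equiv\epsilon_j\,(2)}e(Z[n]/8),\qquad
(a,b,c,d)=\Bigl(\sum_n(-1)^{n\cdot\epsilon_j}e(Z[n]/4)\Bigr)_{0\le j\le3}.$$
The $g_j$ are four of the ten even theta constants. If $W=-Z^{-1}$, then
$(a,b,c,d)$ is proportional to the vector of second order theta constants
\begin{equation}\label{second}
\Bigl(\sum_{n\equiv\epsilon_j\,(2)}e(W[n]/4)\Bigr)_{0\le j\le 3}.
\end{equation}
We use the following classical facts \cite{Ig,Ru}.

\smallskip
(T1) The map $[a:b:c:d]$ identifies the Satake compactification of
$\Gamma(2,4)\backslash\HH_2$ with $\mathbb P^3$, where $\Gamma(2,4)$ is Igusa's
group. We have
\begin{align*}
4g_0^2&=a^2+b^2+c^2+d^2,&4g_1^2&=a^2-b^2+c^2-d^2,\\
4g_2^2&=a^2+b^2-c^2-d^2,&4g_3^2&=a^2-b^2-c^2+d^2.
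\end{align*}
The squares of the other six even theta constants are constant multiples of
$ab\pm cd$, $ac\pm bd$, $ad\pm bc$. At least four of these ten quadrics vanish
at every boundary point.

(T2) The action of $\Sp(\Z)$ on $\mathbb P^3$ includes all permutations of the
coordinates. It also includes $[a:b:c:d]\mapsto[ia:-ib:c:d]$, which comes from
$W\mapsto W+\sm2113$.

(T3) The form $abcd\,\dlog\frac ba\wedge\dlog\frac ca\wedge\dlog\frac da$ is a
constant times $dZ$ times the product of the ten even theta constants. Indeed,
the map in (T1) ramifies along their divisors, so the quotient is a holomorphic
modular form of weight $0$.

\subsection*{Eisenstein series}
A \emph{pair} is a rational $2\times4$ matrix $(C,D)$ of rank $2$ with
$C\,{}^tD$ symmetric. Let $I$ be the space of $\Q$-valued functions $\Phi$ on
pairs with the following two properties. First,
$\Phi(UC,UD)=\det(U)^3\Phi(C,D)$ for $U\in GL_2(\Q)$. Second, on coprime
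integral pairs, $\Phi$ is given by a function of $(C,D)$ modulo some multiple
$l$ of $4$, which is multiplied by $\chi(\det U)$ under $U\in GL_2(\Z/l\Z)$. The
group $\Sp(\Q)$ acts on $I$, and $I\otimes\C$ is the restricted tensor product
of the $p$-adic degenerate principal series $I_p(\frac32,\chi)$.

Let $\alpha$ be a differential form on $\HH_2$ which is multiplied by
$\det(A)^3$ under every real substitution $Z\mapsto AZ\,{}^tA+B$. Put
$$\alpha_\Phi(s)=\sum_\gamma\Phi(C,D)\,\gamma^*\bigl((\det Y)^s\alpha\bigr),$$
where $\gamma=\sm{*}{*}{C}{D}$ runs over $\Sp(\Z)$ modulo the subgroup $C=0$ on
the left. The components of this form are Siegel Eisenstein series, convergent
for $\Re s>0$. We use the following results.

\smallskip
(E1) The form $\alpha_\Phi(s)$ continues holomorphically to a neighbourhood of
$s=0$, where it is uniformly of moderate growth. The map
$\Phi\mapsto\alpha_\Phi:=\alpha_\Phi(0)$ commutes with $\Sp(\Q)$. See
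\cite[\S1]{KR3}. The only possible source of a pole in the constant terms is
$L(\chi,1+2s)$, and $\chi\neq1$.

(E2) We have $(dZ)_\Phi=\EE_\Phi\,dZ$, where $\EE_\Phi$ is a holomorphic modular
form of weight $3$ whose value at the zero-dimensional cusp $(C,D)$ is
$\Phi(C,D)$ \cite{Sh1}. In particular $\EE_\Phi$ determines $\Phi$, and
$$\Phi(1,S)=-\lim_{y\to0}y^6\,\EE_\Phi(-S+iy1_2).$$

(E3) Let $\theta(Z)=\sum_ne(Z[n]/2)$. Then $\theta^6=\EE_\Phi$ for some
$\Phi\in I\otimes\C$. This is the Siegel--Weil formula \cite{KR1} for the
lattice $\Z^6$, which is alone in its genus.

(E4) The representation $I_p(\frac32,\chi)$ is irreducible if $\chi_p\ne1$. If
$\chi_p=1$, its unique irreducible quotient is the trivial representation, so it
is generated by its spherical vector \cite{KR2}. Hence any nonzero $\Phi\in I$
of $2$-power level generates $I$ under $\Sp(\Q)$.

\smallskip
We shall apply this construction to the real $2$-form
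$$\eta=\sum_{\rm cyclic}y_1\bigl(dx_2\wedge dx_3-\tfrac13\,dy_2\wedge dy_3\bigr),
\qquad d\eta=\Im dZ.$$
We have
$d(\eta_\Phi(s))=(d\eta)_\Phi(s)+s\,(\dlog\det Y\wedge\eta)_\Phi(s)$. By (E1)
the last term vanishes at $s=0$. Thus, for $\Phi\in I$,
\begin{equation}\label{deta}
d\eta_\Phi=\Im(\EE_\Phi\,dZ).
\end{equation}

\section{Proof of the theorems}

\subsection{Proof of Theorem \ref{A}}
Both sides of the formula are positive, so we need not follow orientations or
the global signs of square roots.

\medskip
\noindent 1) \emph{The measure as a period.} Let
\begin{gather*}
M=\{\xi\in\C^3:\ \xi_j\ne0,1,\ \ \xi_2\ne\tfrac12\},\qquad
X=\{\xi\in M:\ \xi_1\xi_2\xi_3=\tfrac12\},\\
\varrho=\Bigl(\prod_j\xi_j(\xi_j-1)\Bigr)^{1/2},\qquad
\Omega=\frac{d\xi_1\wedge d\xi_2\wedge d\xi_3}{\varrho}.
\end{gather*}
Let $\LL$ be the real local system of rank one on $M$ with the monodromy of
$\varrho$. Jensen's formula in the variable $y$ shows that $m(R_{4\sqrt2})$ is
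$4/\pi^2$ times the volume of the region
$$0<\alpha_1,\alpha_3<\pi/2,\qquad\alpha_2>0,\qquad
\cos\alpha_1\cosh\alpha_2\cos\alpha_3<1/\sqrt2 .$$
Taking $\xi=(\cos^2\alpha_1,\cosh^2\alpha_2,\cos^2\alpha_3)$, we get
\begin{equation}\label{jensen}
m(R_{4\sqrt2})=\frac1{2\pi^2}\Bigl|\int_\DD\Omega\Bigr|,\qquad
\DD=\{0<\xi_1,\xi_3<1,\ \xi_2>1,\ \xi_1\xi_2\xi_3<\tfrac12\}.
\end{equation}
The form $\Omega$ is real on $\DD$. Let $\sigma$ be the face of $\DD$ which lies
on $X$. We regard $\DD$ and $\sigma$ as chains with coefficients in $\LL$.

\medskip
\noindent 2) \emph{Uniformization of $M$.} Define meromorphic functions on
$\HH_2$ by
\begin{equation}\label{xi}
\begin{gathered}
t=\frac{cd}{ab},\qquad u=\frac{a/b-b/a}{c/d-d/c},\\
\xi_1=\frac{(c+d)^2}{4cd},\qquad\xi_2=\frac{1+t}{2t},\qquad
\xi_3=\frac{u^2-t^2}{1-t^2}.
\end{gathered}
\end{equation}
Then
\begin{equation}\label{three}
\begin{gathered}
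1-t^2=\frac{a^2b^2-c^2d^2}{a^2b^2},\qquad
1-\frac{t^2}{u^2}=\frac{16g_1^2g_3^2}{(a^2-b^2)^2},\\
1-\frac1{u^2}=\frac{(a^2c^2-b^2d^2)(a^2d^2-b^2c^2)}{c^2d^2(a^2-b^2)^2}.
\end{gathered}
\end{equation}
Let $\Pi$ be the product of the three numerators. Up to a constant, it is the
product of the squares of the eight even theta constants other than $g_0,g_2$.
By (T1), each $\xi_j(\xi_j-1)$ is the square of a modular function. So $\varrho$
is single-valued on $\HH_2$. Let $\UU\subset\HH_2$ be the open set
$abcd\,(c^2-d^2)\,\Pi\ne0$.

\begin{lem}\label{unif}
There is a group $G$ with $\Gamma(2,4)\subset G\subset\Sp(\Z)$ such that $\xi$
induces an isomorphism $G\backslash\UU\simeq M$. Moreover
$$\xi^*\Omega=\pm\frac{i\pi^3}4\,F\,dZ,\qquad
F=g_0g_2(g_0^2+g_2^2)(g_1^2+g_3^2).$$
\end{lem}

\begin{proof}
Let $V\subset\mathbb P^3$ be defined by the same inequation as $\UU$. At most
two of the ten quadrics vanish at a point of $V$, so
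$V=\Gamma(2,4)\backslash\UU$ by (T1). The formulas above show that $\xi$ maps
$V$ into $M$.

Conversely, a point of $M$ determines $t\ne0,\pm1$ and $u^2\ne1,t^2$. It
determines $c/d\ne0,\pm1$ up to inversion, then $a/b$ up to sign and inversion,
and finally $(a,b)$ up to a common sign. So each fibre is one orbit of the group
generated by $a\leftrightarrow b$, $c\leftrightarrow d$ and
$(a,b)\mapsto(ia,-ib)$. By (T2) this proves the first assertion.

Modulo $d(c/d)$ we have $\dlog u=\frac{a^2+b^2}{a^2-b^2}\dlog\frac ab$. Hence
\begin{align*}
\xi^*\Omega&=\pm\dlog\frac cd\wedge\frac{\dlog t}{\sqrt{1-t^2}}\wedge
\frac{2\dlog u}{\sqrt{(1-t^2/u^2)(1-1/u^2)}}\\
&=\pm\frac{4(a^4-b^4)\,abcd}{\sqrt\Pi}\,
\dlog\frac ba\wedge\dlog\frac ca\wedge\dlog\frac da .
\end{align*}
Since $a^4-b^4=4(g_0^2+g_2^2)(g_1^2+g_3^2)$, this is a constant multiple of
$F\,dZ$ by (T3).

To find the constant, take $W=iy\sm2112$ with $y\to\infty$. By \eqref{second},
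the leading terms of $b/a$, $c/a$, $d/a$ are $2e(w_1/4)$, $2e(w_3/4)$,
$2e((w_1-2w_2+w_3)/4)$. Also $\Pi\sim a^{10}b^2c^2d^2$. Thus
$\xi^*\Omega\sim\pm\frac4{32}(2\pi i)^3dW=\mp i\pi^3dW$. On the other hand
$g_j\sim\det(Z/i)^{-1/2}$ and $dW=\det(Z)^{-3}dZ$, so $F\,dZ\sim-4\,dW$.
\end{proof}

\noindent 3) \emph{The form $F$ is an Eisenstein series.} We introduce notation
which will serve for both theorems. Let $32\mid N$. Let $\Z_{(N)}$ be the ring
of rationals with denominator prime to $N$, and put
$$\Sigma=\{\gamma\in SL_2(\Z_{(N)}):\ \gamma_{21}\equiv0\ (N),\
\gamma_{22}\equiv1\ (4)\},\qquad\Gamma=\Sigma\cap SL_2(\Z).$$
Thus $\Gamma\simeq\Gamma_0(N)/\pm1$. Let $\psi$ be the trivial character of
$\Sigma$ or, when $N=32$, the character
$\psi_0(\gamma)=(-1)^{\gamma_{12}+\gamma_{21}/32}$.

For a rational symmetric matrix $S=C^{-1}D$, with $(C,D)$ coprime, put
$\delta=\delta(S)=|\det C|$. If $r=1+2s_2\ne0$, put
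$$\gamma_S=\begin{pmatrix}1&-s_1/2\\0&1\end{pmatrix}
\begin{pmatrix}r&0\\0&1/r\end{pmatrix}
\begin{pmatrix}1&0\\8s_3&1\end{pmatrix}
=\frac1r\begin{pmatrix}r^2-4s_1s_3&-s_1/2\\8s_3&1\end{pmatrix}.$$
Each element of $\Sigma$ equals $\gamma_S$ for exactly one $S$. The matrices $S$
which occur are those for which $s_1\in2\Z_{(N)}$, $8s_3\in N\Z_{(N)}$, and $r$
is a unit of $\Z_{(N)}$ congruent to $1$ modulo $4$. Define
$\Phi_{N,\psi}\in I$ by
$$\Phi_{N,\psi}(1,S)=\psi(\gamma_S)\,\chi(\delta)\,\delta^{-3}$$
for these $S$, and by $0$ on all other $GL_2(\Q)$-classes of pairs. Put
$\Phi_0=\Phi_{32,\psi_0}$.

\begin{lem}\label{eis}
We have $F=-4\,\EE_{\Phi_0}$.
\end{lem}

\begin{proof}
For integral symmetric $B$ we have
$\theta((Z+2B)/4)=\sum_ji^{B[\epsilon_j]}g_j$. Average the sixth power against
characters of $B$ modulo $4$. In this way we can isolate the monomials
$\prod g_j^{e_j}$ with $e_3$ even, $e_1+e_3\equiv2\ (4)$ and $e_2+e_3$ odd.
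Their sum is $60F$. By (E1) and (E3), $F=\EE_\Phi$ for some
$\Phi\in I\otimes\C$. We find $\Phi$ from (E2).

At a zero-dimensional cusp exactly four theta constants are nonzero. Their
characteristics form an affine plane in $\mathbb F_2^4$, whose direction
determines the cusp modulo $2$. Every monomial of $F$ contains three different
$g_j$. So $F$ vanishes at the cusp unless the four constants are the $g_j$. This
means that the cusp is congruent to $Z=0$ modulo $2$, that is, it is $(1,S)$
with $S=2B$ and $B$ $2$-integral.

At such a cusp, $y\,g_j(-S+iy1_2)$ tends to the mean of $e(-B[n]/4)$ over
$n\equiv\epsilon_j\ (2)$. By the Chinese remainder theorem this mean is
$i^{-B[\epsilon_j]}\mathfrak g$. Here $\mathfrak g$ is a normalized quadratic
Gauss sum of odd modulus, independent of $j$, with
$\mathfrak g^2=\chi(\delta)/\delta$. Therefore
$$\Phi(1,S)=-(-1)^{b_1}\,i^{-b_3}\bigl(1+(-1)^{b_3}\bigr)^2\chi(\delta)\delta^{-3}
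=-4\Phi_0(1,S).\qedhere$$
\end{proof}

Put $\eta_0=\eta_{\Phi_0}$. The two lemmas and \eqref{deta} give
\begin{equation}\label{prim}
\xi^*\Omega=\pm i\pi^3\EE_{\Phi_0}dZ,\qquad \Re\xi^*\Omega=\mp\pi^3d\eta_0 .
\end{equation}
The group $G$ acts on $\varrho$ by a sign character $\varepsilon$, and so also
on $\EE_{\Phi_0}dZ$. By (E2) it acts by $\varepsilon$ on $\Phi_0$, and by (E1)
on $\eta_0$. Hence $\eta_0$ is a form on the orbifold $G\backslash\UU=M$ with
coefficients in $\LL$. We recall that such equivariant forms compute the
cohomology of the quotient.

\medskip
\noindent 4) \emph{Restriction to a Humbert surface.} Let $\HH$ be the upper
half-plane. We parametrize $\mathcal H=\{z_2=\frac12\}\subset\HH_2$ by
$$\iota(z,w)=\begin{pmatrix}2z&1/2\\1/2&1/(8\bar w)\end{pmatrix},
\qquad(z,w)\in\HH^2.$$

We first describe $S_2(\Gamma,\psi_0)$ for $N=32$. In the variable $z/2$, the
group $\pm\Gamma$ contains $\Gamma_0(128)$ as a normal subgroup. The quotient is
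$(\Z/2\Z)^2$, generated by $\sm1{1/2}01$ and $\sm10{64}1$. The cusp forms fixed
by one or the other generator span the old space. So $S_2(\Gamma,\psi_0)$ is
spanned by the $f(z/2)$, with $f$ a newform of level $128$. There are four such
newforms, attached to $E_0$ and its twists by $-1$ and $\pm2$ \cite{Cr}. They
all have the same symmetric square.

\begin{prop}\label{pull}
The form $\iota^*\eta_{\Phi_{N,\psi}}$ is closed and has character
$\psi\otimes\psi$ under $\Gamma\times\Gamma$. Let $f$ be the newform of an
elliptic curve $E$. If $\psi=1$, assume that its level divides $N$ and put
$\upsilon=f(z)dz$. If $\psi=\psi_0$, assume that its level is $128$ and put
$\upsilon=f(z/2)dz$. Then
$$\int_{z\in\Gamma\backslash\HH}\iota^*\eta_{\Phi_{N,\psi}}\wedge\upsilon(z)
=-\Lambda\,\upsilon(w),\qquad
\Lambda=\frac{4\pi}3\,\frac{L_N(\Sym^2E\otimes\chi,3)}{L_N(\chi,3)\,\zeta_N(4)},$$
and the same holds for $\bar\upsilon$. The index $N$ means that the Euler
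factors at the primes dividing $N$ are omitted.
\end{prop}

\begin{proof}
The form is closed by \eqref{deta}, because $dZ$ vanishes on $\mathcal H$. Let
$\Theta_s(z,w)$ be the pullback of $(\det Y)^s\eta$ by
$$(z,w)\longmapsto W=-\begin{pmatrix}z&1\\1&1/\bar w\end{pmatrix}^{-1}.$$
The matrix with entries $(w_1,w_2+\frac12,w_3)$ is that of the binary quadratic
form $(T_1-zT_2)(T_1-\bar wT_2)/(\bar w-z)$. It follows that $\Theta_s$ is
invariant under the diagonal action of $SL_2(\R)$.

Suppose $\gamma_S\in\Sigma$. With $A=\operatorname{diag}(\sqrt2,r/\sqrt8)$ we
have
$$\iota(z,w)+S=A\begin{pmatrix}z'&1\\1&1/\bar w'\end{pmatrix}A,\qquad
z'=z+\frac{s_1}2,\quad w'=\gamma_Sw+\frac{s_1}2 .$$
A symplectic matrix with lower row $C(1,S)$ sends $Z$ to a real translate of
$-{}^tC^{-1}(Z+S)^{-1}C^{-1}$. So the term of index $S$ in
$\iota^*\eta_{\Phi_{N,\psi}}(s)$ is
$$\psi(\gamma_S)\chi(\delta)\,\delta^{-3-2s}\,(r/2)^{-3}|r/2|^{-2s}\,
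\Theta_s(z,\gamma_Sw).$$
For $p\nmid N$, the $p$-part of $\delta$ is the largest $p$-adic absolute value
of a $2\times2$ minor of $(1,S)$. It does not change when $s_2$ is replaced by
$r/2$. It is therefore $\max(1,|s_1|_p,|s_3|_p,|r^2-4s_1s_3|_p)$, since this
maximum is at least $|r|_p$. Hence the common denominator of the entries of
$\gamma_S$ is $n=\delta|r|$. As $r\equiv1\ (4)$, we have
$\chi(n)=\chi(\delta)\operatorname{sgn}r$. Thus
\begin{equation}\label{unfold}
\iota^*\eta_{\Phi_{N,\psi}}(s)=2^{3+2s}\sum_{\gamma\in\Sigma}
\frac{\psi(\gamma)\chi(n(\gamma))}{n(\gamma)^{3+2s}}\,\Theta_s(z,\gamma w).
\end{equation}
This gives the behaviour under $\Gamma\times\Gamma$.

To compute $\Theta_s$, put $z=i\frac{1+\zeta}{1-\zeta}$ and
$w=i\frac{1+\omega}{1-\omega}$. Then
$$(w_1,w_2+\tfrac12,w_3)=\frac{\bigl(i(1-\zeta)(1-\bar\omega),\ \zeta-\bar\omega,\
i(1+\zeta)(1+\bar\omega)\bigr)}{2(1-\zeta\bar\omega)}.$$
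Write $\rho=1-|\zeta|^2$ and $\langle\phi\rangle=\frac i2\phi\wedge\bar\phi$. We
substitute in $\eta$ at a point where $\omega=0$; by rotation we may take
$\zeta$ real there. The result is
$$\Theta_s=(\rho/4)^s\Bigl(-\tfrac14\langle d\zeta-\rho\,d\omega\rangle
+\tfrac1{12}\langle d\zeta+\rho\,d\omega\rangle\Bigr),$$
where the first term comes from the $dx_j$ and the second from the $dy_j$. If
$\upsilon=h(\zeta)d\zeta$, the part of $\Theta_s\wedge\upsilon$ of degree two in
$\zeta$ is
$-\frac13\rho(\rho/4)^sh(\zeta)\,d\omega\wedge\langle d\zeta\rangle$. Here
$\rho h$ is bounded, since $f$ is a cusp form. The mean value property and the
invariance of $\Theta_s$ give
$$\int_{z\in\HH}\Theta_s(z,w)\wedge\upsilon(z)
=-\frac{\pi}{3(s+2)4^s}\,\upsilon(w).$$

For $\Re s>0$ we unfold \eqref{unfold} and get
$$\int_{\Gamma\backslash\HH}\iota^*\eta_{\Phi_{N,\psi}}(s)\wedge\upsilon
=-\frac{8\pi}{3(s+2)}\sum_{\gamma\in\Gamma\backslash\Sigma}
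\frac{\psi(\gamma)\chi(n(\gamma))}{n(\gamma)^{3+2s}}\,\gamma^*\upsilon .$$
The cosets of denominator $n$ are represented by the matrices
$\pm\frac1n\sm{n_1}{2m}0{n_2}$ with $n_1n_2=n^2$, $m$ modulo $n_2$ and
$\gcd(n_1,m,n_2)=1$. On these $\psi=1$, and they form the primitive part of the
Hecke operator $T_{n^2}$. Put $s'=3+2s$ and let $a_f(n)$ be the coefficients of
$f$. The last sum is then $\upsilon$ times
$$\frac1{L_N(\chi,s')}\sum_{(n,N)=1}\frac{\chi(n)a_f(n^2)}{n^{s'}}
=\frac{L_N(\Sym^2E\otimes\chi,s')}{L_N(\chi,s')\,\zeta_N(2s'-2)} .$$
By (E1) we may let $s\to0$. The assertion for $\bar\upsilon$ follows by complex
conjugation.
\end{proof}

For the rest of this subsection $N=32$ and $\psi=\psi_0$. Since
$L(\chi,3)=\pi^3/32$ and $\zeta_N(4)=\pi^4/96$, we have
\begin{equation}\label{Lambda}
\Lambda=4096\,\pi^{-6}L(\Sym^2E_0\otimes\chi,3)\ne0 .
\end{equation}

\medskip
\noindent 5) \emph{The Humbert surface is $X$.} Let $G_{\mathcal H}$ be the
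stabilizer of $\mathcal H$ in $G$. Consider the geodesics
$\ell_1=\{\Re z=\frac12\}$ and $\ell_2=\{\Re w=0\}$.

\begin{lem}\label{humb}
{\rm(i)} The map $\xi$ induces an isomorphism
$G_{\mathcal H}\backslash(\mathcal H\cap\UU)\simeq X$.

{\rm(ii)} The group $\Gamma\times\Gamma$ acts on $\mathcal H$ as a subgroup of
finite index of $G_{\mathcal H}$, on which $\varepsilon=\psi_0\otimes\psi_0$.

{\rm(iii)} The functions $\xi_1$ and $\sqrt{1-\xi_3}$ are local coordinates on
$\mathcal H$ at each point of $\ell_1\times\ell_2$. The image of
$\ell_1\times\ell_2$ is $\sigma$ together with its open edge $\xi_3=1$. As a
chain with coefficients in $\LL$, this image is $\pm2\sigma$.

{\rm(iv)} Along a sequence in a compact subset of $\mathcal H$ on which $\xi_1$
is bounded, $\xi_1-1$ and $\xi_2-1$ stay in a compact subset of $\C^\times$.
\end{lem}

\begin{proof}
Put $\tau=4z$ and $\tau'=1/(4\bar w)$. In terms of Jacobi's theta constants, let
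$$\mu=\frac{\vartheta_2(\tau)\vartheta_4(\tau')}{\vartheta_3(\tau)\vartheta_3(\tau')},
\qquad
\nu=\frac{\vartheta_4(\tau)\vartheta_2(\tau')}{\vartheta_3(\tau)\vartheta_3(\tau')},
\qquad\Delta=(1-\nu)^2-\mu^2 .$$
On $\mathcal H$ we have $e(Z[n]/4)=i^{n_1n_2}e((\tau n_1^2+\tau'n_2^2)/8)$. We
separate the terms by the parity of $n$. Those with $n_1,n_2$ both odd cancel,
and we find
$$[a:b:c:d]=[1+\mu+\nu:1-\mu+\nu:1+\mu-\nu:1-\mu-\nu].$$
Hence $t=\Delta/(\Delta+4\nu)$ and $u=t(1+\nu)/(1-\nu)$, and so
\begin{equation}\label{onH}
\xi_1=\frac{(1-\nu)^2}{\Delta}=1+\frac{\mu^2}\Delta,\quad
\xi_2=1+\frac{2\nu}\Delta,\quad
\xi_3=\frac{\Delta^2}{2(1-\nu)^2(\Delta+2\nu)} .
\end{equation}
Thus $\xi_1\xi_2\xi_3=\frac12$. Assertion (iv) also follows, because $\mu$ and
$\nu$ have no zeros or poles.

The translates of $\mathcal H$ under $G$ are components of the inverse images of
finitely many planes, so they form a locally finite family. Hence the map in (i)
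is finite and generically injective. Since $X$ is smooth and connected, it is an
isomorphism.

The two factors $\Gamma$ act on $\tau$ and $\tau'$ through elements of
$\Gamma(4)$. In the first case the lower left entry is divisible by $8$, and in
the second case the upper right entry is. An element $\gamma\in\Gamma(4)$
multiplies $\vartheta_2/\vartheta_3$ by $(-1)^{\gamma_{12}/4}$ and
$\vartheta_4/\vartheta_3$ by $(-1)^{\gamma_{21}/4}$. So $\Gamma\times\Gamma$
fixes $\mu^2$ and $\nu$, hence $\xi$, and by (i) it acts through
$G_{\mathcal H}$. The index is finite because $\Gamma\times\Gamma$ is a lattice.
The two characters agree, since both describe the action on $\iota^*\eta_0$,
which is nonzero by \eqref{Lambda}. This proves (ii).

On $\ell_1\times\ell_2$ write the elliptic moduli $\vartheta_2^2/\vartheta_3^2$
at $\tau-2$ and $\tau'$ as $\sin\varphi$ and $\sin\varphi'$. Then
$(\varphi,\varphi')\in(0,\frac\pi2)^2$ are coordinates, $\mu=i\mu'$ with
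$\mu',\nu>0$, and
$$\mu'^2\pm\nu^2=\sin(\varphi\pm\varphi').$$
So each of the two triangles cut out by $\varphi+\varphi'=\frac\pi2$ is mapped
diffeomorphically onto the quarter disc $\mu'^2+\nu^2<1$. The map has a simple
fold along their common edge. By \eqref{onH},
$$\frac{1-\xi_1}{\xi_1}=\frac{\mu'^2}{(1-\nu)^2},\qquad
\frac{\xi_2-1}{\xi_1}=\frac{2\nu}{(1-\nu)^2},\qquad
\frac{1-\xi_3}{\xi_3}=\frac{(1-\nu^2)^2-\mu'^4}{\Delta^2}.$$
The first two formulas identify the half strip $\mu'>0$, $0<\nu<1$ with
$\{0<\xi_1<1,\ \xi_2>1\}$. The third shows that the quarter disc corresponds to
$\sigma$, and that $1-\xi_3$ vanishes to order exactly two on the fold. Across
the fold both the orientation and the sign of $\varrho$ change. The two
triangles therefore give the same twisted chain, which proves (iii).
\end{proof}

\noindent 6) \emph{An intersection number.} The stabilizer in $\Gamma$ of a cusp
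$p/q$ is generated by $\sm{1-hpq}{hp^2}{-hq^2}{1+hpq}$, where
$h=32/\gcd(32,q^2)$. Exactly one of $hp^2$ and $hq^2/32$ is odd, so $\psi_0=-1$
on this generator. Consequently
$H^*_c(\Gamma\backslash\HH,\psi_0)=H^*(\Gamma\backslash\HH,\psi_0)$. This
cohomology lies in degree one, and is spanned by the forms
$\upsilon,\bar\upsilon$ of Proposition \ref{pull}. By that proposition and the
K\"unneth formula, the class of $\iota^*\eta_0$ is $\pm\Lambda$ times the class
of the diagonal.

We can also write $\iota^*\eta_0=\alpha+d\beta$, where $\alpha$ and $\beta$ have
character $\psi_0\otimes\psi_0$ and $\alpha$ has compact support modulo
$\Gamma\times\Gamma$. By Lemma \ref{humb}(ii) we may average, and assume that
both have character $\varepsilon$ under $G_{\mathcal H}$. They are then orbifold
forms on $X$ with coefficients in $\LL$. By Lemma \ref{humb}(iii),
$$2\int_\sigma\alpha=\pm\int_{\ell_1\times\ell_2}\alpha
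=\pm\Lambda\,(\ell_1\cdot\ell_2),$$
where $\ell_1\cdot\ell_2$ is the intersection number on $\Gamma\backslash\HH$
with coefficients in $\psi_0$.

No translate $\gamma\ell_2$ crosses $\ell_1$. Indeed, a crossing would require
$(2\gamma_{11}-\gamma_{21})\gamma_{22}$ and
$(2\gamma_{12}-\gamma_{22})\gamma_{21}$ to have opposite signs, and these are
even integers with difference $2$. The cusps $0,\frac12,\infty$ are
inequivalent. Make $\ell_1$ into a compact twisted cycle by cutting off its ends
and adding at each end a horocycle with coefficient $\pm\frac12$. Only the
horocycle at $\infty$ meets $\ell_2$, and it does so once. Hence
$\ell_1\cdot\ell_2=\pm\frac12$, and
\begin{equation}\label{sigma}
\int_\sigma\alpha=\pm\Lambda/4 .
\end{equation}

\medskip
\noindent 7) \emph{Stokes' formula.} It remains to prove that
\begin{equation}\label{stokes}
\int_\DD\Omega=\pm\pi^3\int_\sigma\alpha .
\end{equation}
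Since $\DD$ is not compact, we first replace it by a compact chain.

Put $v=1/\xi_2$ and $\kappa=\xi_1\xi_2\xi_3$. Then $M$ is open in the quadric
cone $\xi_1\xi_3=v\kappa$, and $\DD$ is the part of this cone where
$0<\xi_1,\xi_3,v<1$ and $0<\kappa<\frac12$. Let $\tilde M$ be a small resolution
of the cone; it is a smooth toric variety. The closure of $\DD$ in $\tilde M$ is
a compact manifold with corners, disjoint from the divisor $v=2$. It has one
face on $\kappa=\frac12$. Its seven other faces lie on $\xi_1=1$, $\xi_3=1$,
$v=1$ and on the four toric divisors.

These eight divisors cross normally near the closure of $\DD$. Over the vertex
only toric divisors occur. Elsewhere one of the four coordinates is nonzero, and
it suffices to eliminate its partner in $\xi_1\xi_3=v\kappa$. Now
$$\Omega=\pm\Bigl(\frac{\xi_1\xi_3}{(1-\xi_1)(1-\xi_3)(1-v)}\Bigr)^{1/2}
\dlog\xi_1\wedge\dlog v\wedge\dlog\xi_3,$$
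and $\xi_1\xi_3$ has a simple zero on each toric divisor. So along each of the
seven faces, $\LL$ has monodromy $-1$ and $\Omega$ has exponent $-\frac12$.

We apply the usual regularization of twisted chains \cite[\S3.2]{AK}, with
tubular neighbourhoods compatible with the divisor $\kappa=\frac12$. In the
direction normal to each of the seven faces, the segment $(0,\epsilon]$ is
replaced by the circle of radius $\epsilon$ with coefficient $\pm\frac12$. At
the corners one takes products. This gives a compact twisted chain
$\DD_\epsilon$ in $M$, whose boundary is the regularization
$\sigma_\epsilon\subset X$ of $\sigma$. By \eqref{prim}, and because $\alpha$
represents the class of $\eta_0$ on $X$,
$$\int_{\DD_\epsilon}\Re\Omega=\pm\pi^3\int_{\sigma_\epsilon}\alpha .$$

Let $\epsilon\to0$. The left side tends to $\int_\DD\Omega$, since all the
exponents exceed $-1$. By Lemma \ref{humb}(iv), $\alpha$ vanishes near the
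closed edges of $\sigma$ on which $\xi_1=1$, $v=1$ or $v=0$. The only other edge
is $\xi_3=1$. There $\alpha$ is smooth in the coordinates
$\xi_1,\sqrt{1-\xi_3}$ by Lemma \ref{humb}(iii), so the tube contributes
$O(\sqrt\epsilon)$. This proves \eqref{stokes}.

Combining \eqref{jensen}, \eqref{stokes}, \eqref{sigma} and \eqref{Lambda}, we
obtain
$$m(R_{4\sqrt2})=\frac1{2\pi^2}\cdot\pi^3\cdot\frac\Lambda4
=\frac{512}{\pi^5}L(\Sym^2E_0\otimes\chi,3).$$
\qed

\subsection{Proof of Theorem \ref{B}}
Let $\mathcal F$ be the field of Siegel modular functions of all levels with
cyclotomic Fourier coefficients. By Shimura's reciprocity law \cite{Sh2}, the
action of $\Sp(\Q)$ on $\mathcal F$ extends to a smooth action of
$\operatorname{GSp}_4(\mathbb A_f)$. The matrices
$\operatorname{diag}(1,1,x,x)$ with $x\in\hat\Z^\times$ give the action of
$\operatorname{Gal}(\Q^{\rm ab}/\Q)$ on the coefficients. For $l\ge3$, let
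$\mathcal A_l$ be the Siegel threefold of principal level $l$, with the model
over $\Q$ defined by rational Fourier coefficients. We use the analogous model
of the modular curve $Y(l)$.

\medskip
\noindent 1) \emph{An unramified symbol.} Since $\xi_j(\xi_j-1)$ is a square in
$\mathcal F$, we can write $\xi_j=(1+h_j)^2/4h_j$ with $h_j\in\mathcal F$. Let
$$\mathbf h=\{h_1,h_2,h_3\}\in K_3^M(\mathcal F)\otimes\Q .$$
By \eqref{prim}, after inverting $h_1$ if necessary, we have
$\dlog\mathbf h=i\pi^3\EE_{\Phi_0}dZ$.

The function $h_j$ has a zero or a pole only where $\xi_j=\infty$. Every divisor
of $\HH_2$ lies over a divisor of $\mathbb P^3$. By \eqref{xi}, there are only
three cases to consider:
\begin{itemize}
\item on $cd=0$ we have $\xi_3=0$;
\item on $c=\pm d$ we have $\xi_1\in\{0,1\}$;
\item on $ab=\pm cd$ we have $\xi_2\in\{0,1\}$.
\end{itemize}
In each case one of the $h_j$ restricts to $\pm1$, so the tame symbol is
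torsion. The higher differentials on $\mathbf h$ in the coniveau spectral
sequence also vanish, because $H^0_{\mathcal M}(k,\Q(1))$ and
$H^{-2}_{\mathcal M}(k,\Q(0))$ are zero for any field $k$. Thus, for suitable
$l$, the symbol $\mathbf h$ extends to a class in
$H^3_{\mathcal M}(\mathcal A_{l,\Q^{\rm ab}},\Q(3))$.

The regulator of this class, in analytic Deligne cohomology, is given by a real
$2$-form with differential $\Re\dlog\mathbf h$, modulo exact forms. Over $\UU$
it is the standard regulator form of the symbol. This form changes sign when any
$h_j$ is inverted, so it is a form on $M$ with coefficients in $\LL$. Its
difference with $-\pi^3\eta_0$ is closed. Now $M$ is a product of three
punctured lines, and $\LL$ is a product of three nontrivial local systems. Hence
$H^2(M,\LL)=0$, and the difference is exact. A class in $H^2(\mathcal A_l,\R)$
which vanishes on a dense Zariski open set is a combination of divisor classes.
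So the regulator on $\mathcal A_l$ is $-\pi^3\eta_0$ modulo divisor classes.

\medskip
\noindent 2) \emph{Change of level.} Let $\mathcal K$ be the $\Q$-span of the
translates of $\mathbf h$ under $\Sp(\Q)$, or equivalently under
$\Sp(\mathbb A_f)$. Let $\mathbf k\in\mathcal K$. By (E1) and (E2),
$\dlog\mathbf k=i\pi^3\EE_\Phi dZ$ for a unique $\Phi\in I$. By step 1),
$\mathbf k$ extends to some $\mathcal A_l$, and any extension has regulator
$-\pi^3\eta_\Phi$ modulo divisor classes. By (E4), every $\Phi\in I$ occurs.

The $\xi_j$ have rational Fourier coefficients, so Galois conjugation sends
$\mathbf h$ to $\pm\mathbf h$. It also normalizes $\Sp(\mathbb A_f)$. Therefore
it preserves $\mathcal K$.

Choose $N$ divisible by $32$ and by the conductor of $E$. Define $\Phi^*\in I$
by $\Phi^*(1,S)=\chi(\delta)\delta^{-3}$ if $s_1\in2\Z_{(N)}$ and
$2s_2,8s_3\in N\Z_{(N)}$, and by $0$ on all other classes of pairs. By Siegel's
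formula (see \cite{Sh1}), the Fourier coefficients of $\EE_{\Phi^*}$ are
supported on $T>0$. The coefficient of index $T$ is a rational multiple of
$$\pi^5(\det T)^{3/2}\,\frac{L(\chi_T,2)}{L(\chi,3)\zeta(4)},$$
where $\chi_T$ is the character of $\Q(\sqrt{\det T})$. These numbers are
rational. It follows that
$$\EE_{\Phi'}(Z):=\sum_{r\in(\Z/N\Z)^\times}\chi(r)\,
\EE_{\Phi^*}(z_1,z_2+\tfrac r2,z_3)$$
has its coefficients in $i\Q$.

Take a class on some $\mathcal A_l$ attached to $\Phi'$, and project it to the
$\chi$-eigenspace of the Galois group. This does not change its logarithmic
derivative, so the projection $\Xi'$ is still attached to $\Phi'$. It is defined
over $\Q(i)$.

The terms with $r\equiv1\ (4)$ in $\EE_{\Phi'}dZ$ add up to
$\EE_{\Phi_{N,1}}(z_1,z_2+\frac12,z_3)dZ$. The other terms give the pullback of
this form by $z_2\mapsto-z_2$. So, modulo divisor classes, the restriction of
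$\Xi'$ to the diagonal $Y(l)^2=\{z_2=0\}$ has regulator
$-2\pi^3\iota^*\eta_{\Phi_{N,1}}$.

\medskip
\noindent 3) \emph{Projection to $E\times E$.} For $l$ sufficiently divisible,
the formula
$$(z_1,z_3)\longmapsto(z,-\bar w)=(z_1/2,\,-1/(8z_3))$$
defines a finite morphism $Y(l)^2\to Y_0(N)^2$ over $\Q$. Push the class forward
by this morphism. By modularity and the Manin--Drinfeld theorem, $h^1(E)$ is a
direct factor of the motive of $Y_0(N)$. In cohomology the projection is given
by pairing with $f(z)dz$ and its conjugate, where $f$ is the newform of $E$.
Apply this projection in both variables, and then project to $\Sym^2h^1(E)$.

The divisor classes are killed, since $E$ has no complex multiplication. By
Proposition \ref{pull}, $\iota^*\eta_{\Phi_{N,1}}$ has the same projection as
$\pm\Lambda$ times the cycle $z=w$. In the coordinates $(z,-\bar w)$ this cycle
is the graph of complex conjugation. The regulator of the resulting class is
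therefore a nonzero rational multiple of $\pi^3\Lambda\,\mathfrak c$. Finally,
$\Lambda\in\Q^\times\pi^{-6}L(\Sym^2E\otimes\chi,3)$, and we obtain $\Xi$ by
rescaling. \qed

\section{Some applications}

\subsection{Numerical value of the measure}
Let $\lambda$ be Legendre's modular function, let $q=e^{\pi i\tau}$, and put
$$K(\tau)=\sum_{0\ne\omega\in\Z+\Z\tau}
\Bigl(2\Re\frac1{\omega^3\bar\omega}+\frac1{\omega^2\bar\omega^2}\Bigr).$$
Samart \cite[Prop.~2.1]{Sa1} proved the analogue of Bertin's formulas for $R_k$.
If $k^2=16/(\lambda(\tau)(1-\lambda(\tau)))$ and $\Im\tau\ge1$, then
\begin{equation}\label{EK}
\begin{aligned}
2m(R_k)&=\pi\Im\tau+16\Re\sum_{n\ge1}\Bigl(\sum_{d\mid n}d^3\Bigr)
\frac{q^n-4q^{4n}}n\\
&=\frac{\Im\tau}{\pi^3}\bigl(16K(2\tau)-K(\tau/2)\bigr).
\end{aligned}
\end{equation}
On the domain $|\tau|>1$, $|\Re\tau|<1$ we have $\Re\lambda<\frac12$, and so
$k^2\notin[0,64]$. There $R_k$ does not vanish on the torus, and all three
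members of \eqref{EK} are real analytic. The formula therefore holds on this
domain. By continuity it holds on the arc $|\tau|=1$ (compare \cite{Zh}).

Let $\tau_0\approx0.3668+0.9303\,i$ be the point of this arc where
$\lambda=(1+i)/2$. Then $k^2=32$, and the $q$-series gives
$$m(R_{4\sqrt2})\approx1.5553 .$$
On the other side, the Euler product over $p<100$ gives
$L(\Sym^2E_0\otimes\chi,3)\approx0.9296$, and $512/\pi^5$ times this number is
approximately $1.5553$. This check plays no part in the proof.

\subsection{Eisenstein--Kronecker series and the symmetric square}
The lattice $\Z+\Z\tau_0$ uniformizes $E_0$. Theorem \ref{A} and \eqref{EK} thus
give the following identity.

\begin{cor}
We have
$$L(\Sym^2E_0\otimes\chi,3)=\frac{\pi^2\Im\tau_0}{1024}
\bigl(16K(2\tau_0)-K(\tau_0/2)\bigr).$$
\end{cor}

For curves without complex multiplication, relations between symmetric square
$L$-values at $s=3$ and Eisenstein--Kronecker series were found numerically by
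Mestre and Schappacher \cite{MS}, and were conjectured in general by Goncharov
\cite{Go}. Their formulas involve a $2\times2$ determinant. The twist by $\chi$
reduces the rank to one, and the corollary proves a relation of this kind.

\end{document}
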